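# A necessary and sufficient condition for the continuity of Markov local times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise the Borel right processes whose local times are jointly continuous, with no assumption of symmetry, duality or spatial homogeneity. This proves a conjecture of Eisenbaum and Kaspi. We also determine the oscillation of the local times at each point up to universal constants. The same argument characterises boundedness and continuity of Markovian permanental processes, and gives the order of the blanket time of every finite irreducible continuous-time Markov chain.

## 1. Introduction

### 1.1 The problem and previous results

When does a Markov process have local times that are jointly continuous in space and time? The known sharp answers use the majorizing measure condition. A compact metric space $(K,\rho)$ satisfies this condition if it carries a probability measure $\mu$ with

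$$\lim_{\delta\to0}J_\mu(\delta)=0,\qquad J_\mu(\delta)=\sup_{x\in K}\int_0^\delta\sqrt{\log\frac1{\mu(B(x,\varepsilon))}}\,d\varepsilon. \tag{MM}$$

- Getoor and Kesten [11] gave a sufficient condition and a necessary condition for general processes, with a gap between them.
- Barlow and Hawkes [1, 2, 3] solved the problem for Lévy processes. Marcus and Rosen [13] solved it for strongly symmetric processes, using Dynkin's isomorphism.
- Eisenbaum and Kaspi [7] proved that (MM) is sufficient for recurrent processes with a dual. They obtained necessity only by also assuming a functional central limit theorem, and conjectured that continuity alone implies (MM) [7, Remark 1.4].
- Marcus and Rosen [14] proved sufficiency without duality, and for permanental processes. They record the question of Eisenbaum and Kaspi of finding necessary and sufficient conditions for continuity and boundedness of permanental processes. In [15] they gave a one-scale (Sudakov-type) test for unboundedness, whose metric form restricts the asymmetry of the kernel.
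- In 2026, Fitzsimmons and Rosen [10, Section 5] left open the characterisation of joint continuity for Feller Brownian motions that leave the origin by jumps.

To our knowledge, necessity in general has remained open. We prove it here.

### 1.2 Results

Put $N_n=2^{2^n}$. For a finite metric space $(F,\rho)$ let

$$\gamma_2(F,\rho)=\min\max_{x\in F}\sum_{n\ge0}2^{n/2}\operatorname{diam}A_n(x).$$

The minimum is over refining sequences of partitions $\mathcal A_n$ with $|\mathcal A_0|=1$ and $|\mathcal A_n|\le N_n$, and $A_n(x)$ is the cell containing $x$. For an infinite set, take the supremum over its finite subsets. If $\rho$ is a metric on a topological space, define

$$\omega_\rho(x)=\inf\{\gamma_2(U,\rho):U\text{ a neighbourhood of }x\}.$$

We call $\rho$ *continuous* if $\rho(x,y)\to0$ whenever $y\to x$. Since $\gamma_2$ dominates the diameter, $\omega_\rho\equiv0$ implies that $\rho$ is continuous.

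Let $X$ be a Borel right process and $T_y=\inf\{t>0:X_t=y\}$. Let $S$ be a set of states that are regular for themselves, so that each has a local time. Give $S$ any separable metrizable topology, for example that of the state space. Normalise the local times by

$$E^x\int_0^\infty e^{-t}\,dL^y_t=\psi(x,y):=E^xe^{-T_y},$$

and put

$$d(x,y)=\sqrt{1-\psi(x,y)\psi(y,x)}.$$

This is a metric, because $\psi(x,z)\ge\psi(x,y)\psi(y,z)$ and $\psi(x,y)<1$ for $x\ne y$. Versions of local times are understood under every $P^z$.

**Theorem 1.** Let $g:S\to(0,\infty)$. The process $g(x)L^x_t$ has a version that is jointly continuous on $S\times[0,\infty)$ if and only if $g$ is continuous and $\omega_d\equiv0$.

For locally compact $S$, the condition $\omega_d\equiv0$ says exactly that $d$ is continuous and every compact set satisfies (MM); see Lemma 8. The new part of Theorem 1 is necessity. Sufficiency is essentially known, and we include a short proof in this generality.

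**Theorem 2.** There are universal constants $c,C>0$ with the following property. Suppose $d$ is continuous, $D\subset S$ is countable and dense, and $x\in D$. Then $P^x$-almost surely, for all $t>0$,

$$c\,\omega_d(x)\le\inf_U\sup_{y\in U\cap D}\sqrt{L^y_t}-\sqrt{L^x_t}\le C\,\omega_d(x),$$

where $U$ runs over the neighbourhoods of $x$. In particular, the local times are bounded near $x$ if and only if $\omega_d(x)<\infty$.

In the setting of [7], $X$ is recurrent and has a Borel right dual, and all states are regular and communicate. Let $\ell^x$ be the local times normalised by the invariant measure. Let $u_0$ be the potential density of $X$ killed on hitting a fixed state. There is a centred Gaussian process $\phi$ with covariance $u_0(x,y)+u_0(y,x)$ [7].

**Corollary 3 (the Eisenbaum–Kaspi conjecture).** In this setting, $\ell$ has a jointly continuous version on $S\times[0,\infty)$ if and only if $\phi$ has a continuous version on $S$. In particular, joint continuity for the canonical metric of $\phi$ implies (MM) on every set that is compact for that metric.

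Next consider Brownian motion on $[0,\infty)$ that leaves $0$ only by jumps. The jump measure $\eta$ is infinite and satisfies $\int(1\wedge z)\,\eta(dz)<\infty$. This is the case $p=q=0$ of [10].

**Corollary 4.** The local times of this process, suitably normalised, have a jointly continuous version on $[0,1]\times[0,\infty)$ if and only if

$$\lim_{y\downarrow0}\frac{h(y)}{\log\log(1/y)}=\infty,\qquad\text{where } h(y)=\int\Big(1\wedge\frac zy\Big)\eta(dz).$$

For $\alpha>0$, an *$\alpha$-permanental process* $\theta$ with kernel $G$ satisfies

$$E e^{-\sum_{w\in W}\lambda_w\theta_w}=\det(I+G_W\operatorname{diag}\lambda)^{-\alpha}$$

for every finite $W$. We assume that $G\ge0$ and that each $G_W$ has an inverse with non-positive off-diagonal entries. This is the class associated with transient Markov processes [8, 15]. Put

$$\bar d(x,y)^2=G(x,x)+G(y,y)-2\sqrt{G(x,y)G(y,x)}.$$

**Theorem 5.**

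(a) If the index set $S$ is countable, then

$$E\sup_S\theta\asymp_\alpha\sup_xG(x,x)+\gamma_2(S,\bar d)^2.$$

If the right side is infinite, then $\sup_S\theta=\infty$ almost surely.

(b) If $S$ is separable and metrizable, then $\theta$ has a continuous version if and only if $\omega_{\bar d}\equiv0$.

Thus, on compact index sets, the sufficient condition of [14] is also necessary.

Finally, take an irreducible continuous-time chain on a finite set $V$, with $|V|\ge2$ and stationary law $\pi$. Put

$$\ell^x_t=\frac1{\pi_x}\int_0^t1\{X_s=x\}\,ds,\qquad\kappa(x,y)=E^xT_y+E^yT_x.$$

For $0<\delta<1$, the blanket time is $\tau_\delta=\inf\{t>0:\min_x\ell^x_t\ge\delta\max_x\ell^x_t\}$.

**Theorem 6.** With universal constants $c,C>0$,

$$c\,\delta\,\gamma_2(V,\sqrt\kappa)^2\le\max_zE^z\tau_\delta\le C(1-\delta)^{-2}\gamma_2(V,\sqrt\kappa)^2.$$

Ding, Lee and Peres [6] proved this equivalence for reversible walks, obtaining the lower bound from the cover time. Without reversibility the cover time is still at most $C\gamma_2^2$ (Lehec [12]), but it can be much smaller. On the directed $n$-cycle it is $n-1$, while $\gamma_2^2\asymp n\log n$.

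### 1.3 Method

We start from the idea of Croydon [5], which has its roots in [1]. A process watched only at two points gives a subgaussian estimate for the difference of their local times. The constants are universal, and the metric is a resistance-type metric. In [5] this estimate is chained to give upper bounds for reversible walks.

We use the same estimate to prove *lower* bounds, in three steps.

1. Watch the process on a separated set. A non-reversible form of Foster's resistance identity shows that half of the points have long holding times. Foster's theorem plays a related role in [6].
2. These holding times are independent given the jump chain. Hence the maximum over the set exceeds the *empirical median* by the Sudakov amount, with overwhelming probability.
3. The two-point estimate passes a large value at one point to the empirical median of any fixed nearby set, however large that set is.

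The gains at successive scales therefore add up. No isomorphism theorem is needed.

## 2. Chaining tools

Consider the following hypothesis on random elements $Y_x$ of a separable Banach space.

**(H1)** For all $x,y$ and all $u\ge1$, $\;P\big(\|Y_x-Y_y\|>\beta u\rho(x,y)\big)\le6e^{-u^2}$.

The next two lemmas are standard in substance.

**Lemma 7.** Assume (H1).

(a) If $U$ is countable and $u\ge1$, then with probability at least $1-e^{-u^2}$,

$$\|Y_x-Y_y\|\le16\beta\big(\gamma_2(U,\rho)+u\rho(x,y)\big)\quad\text{for all }x,y\in U.$$

(b) Suppose the index set $S$ is separable and metrizable, $\omega_\rho\equiv0$, and $D$ is countable and dense. Then almost surely $Y|_D$ extends continuously to $S$, and the extension is a version of $Y$.

*Proof.* (a) We may assume $U$ is finite. Take optimal partitions, choose a point in each cell, and let $\pi_nx$ be the point chosen in $A_n(x)$. Let $k$ be least with $2^k\ge u^2$. Outside an event of probability

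$$\sum_{n\ge k}24N_{n+1}^2e^{-16\cdot2^n}\le e^{-u^2},$$

we have $\|Y_v-Y_w\|\le4\beta2^{n/2}\rho(v,w)$ for all $n\ge k$ and all $v,w\in\pi_nU\cup\pi_{n+1}U$.

Summing along the chain gives $\|Y_x-Y_{\pi_kx}\|\le4\beta\gamma_2$, and likewise for $y$. Also $\rho(\pi_kx,\pi_ky)\le\rho(x,y)+2^{1-k/2}\gamma_2$. The triangle inequality gives (a).

(b) Fix a countable base. Almost surely, for every basic set $U$ with $\gamma_2(U,\rho)<\infty$, the bound in (a) holds on $U\cap D$ for some finite $u$. Since $\rho$ is continuous, the oscillation of $Y|_D$ at each point of $U$ is then at most $16\beta\gamma_2(U,\rho)$. So the oscillation vanishes at every point of $S$. The extension is a version because (H1) gives continuity in probability. ∎

We use three results of Talagrand.

**(T1)** [17] For a centred Gaussian process on a countable set $U$ with canonical metric $\rho$, one has $E\sup_U\phi\asymp\gamma_2(U,\rho)$.

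**(T2)** [18, 19] For a compact metric space, $\gamma_2(K,\rho)\asymp\inf_\mu J_\mu(\infty)$.

**(T3)** (Partitioning theorem, [19, Theorem 2.3.16].) Let $(V,\rho)$ be finite and let $r\ge4$ be an integer. Call nonempty sets $H_1,\dots,H_m$ *$(a,r)$-separated* if $H_i\subset B(t_i,a/r)$ for points $t_i$ with $a\le\rho(t_i,t_j)\le2ra$ for $i\ne j$. Let $F_0\ge F_1\ge\cdots$ be finite nonnegative functions on the nonempty subsets of $V$, increasing under inclusion. Suppose that

$$F_n\Big(\bigcup_iH_i\Big)\ge a2^{n/2}+\min_iF_{n+1}(H_i)$$

for all $n\ge0$, all $a>0$, and all $(a,r)$-separated families of $N_{n+1}$ sets. Then $\gamma_2(V,\rho)\le Cr\,(F_0(V)+\operatorname{diam}V)$.

The $\gamma_2$ functional of a finite set depends continuously on the distances. Hence, if $\rho$ is continuous, $U$ is open and $D$ is dense, then

$$\gamma_2(U\cap D,\rho)=\gamma_2(U,\rho).\tag{1}$$

We will use the Gaussian continuity criterion in the following form.

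**(G)** A centred Gaussian process on a separable metrizable space has a continuous version if and only if $\omega_\rho\equiv0$ for its canonical metric $\rho$.

Sufficiency is Lemma 7(b). Conversely, if $\phi$ is continuous then so is $\rho$, and $\sup_{y\in U\cap D}|\phi_y-\phi_x|$ decreases to $0$ as $U$ shrinks to $x$. The convergence also holds in mean, by integrability of bounded Gaussian suprema. Now apply (T1) and (1).

**Lemma 8.** On a locally compact metrizable space, $\omega_\rho\equiv0$ if and only if $\rho$ is continuous and every nonempty compact set satisfies (MM).

*Proof.* Suppose $\omega_\rho\equiv0$ and $K$ is compact. For each $n$, cover $K$ by finitely many compact sets $K_{nj}\subset K$ with $\gamma_2\le1/n$. Take measures $\mu_{nj}$ on them from (T2). Set $\mu=\sum w_{nj}\mu_{nj}$, with positive weights summing to one. For every $n$,

$$J_\mu(\delta)\le C/n+\delta\max_j\sqrt{\log(1/w_{nj})},$$

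which gives (MM).

Conversely, let $\mu$ satisfy (MM) on a compact neighbourhood $K$ of $x$. Let $F\subset K$ be finite with diameter at most $\delta$. The image $\mu'$ of $\mu$ under a nearest-point map to $F$ satisfies $\mu'(B(y,2\varepsilon))\ge\mu(B(y,\varepsilon))$ for $y\in F$. By (T2), $\gamma_2(F,\rho)\le CJ_\mu(\delta)$. Hence $\omega_\rho(x)=0$. ∎

## 3. The lower bound

Let $\xi_k$ denote a gamma variable of shape $k$ and rate one, with $\xi_0=0$. Fix $\alpha>0$. We call a finite vector $(Z_w)_{w\in W}$ a *gamma mixture with scales $s_w$* if its law can be produced as follows:

- draw a random vector of shapes $K\in(\{0\}\cup[\alpha,\infty))^W$;
- given $K$, let the $Z_w$ be independent, with $Z_w$ distributed as $s_w\sqrt{\xi_{K_w}}$.

Subvectors of gamma mixtures are gamma mixtures. A set is *$a$-separated* if its distinct points are at distance at least $a$. Our second hypothesis is the following.

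**(H2)** Let $a>0$ and $M\ge1$. Every finite $a$-separated set $F$ with $\operatorname{diam}F\le Ma$ and $|F|\ge\beta M$ has a subset $W$ with $|W|\ge|F|/(\beta M)$ on which $Z$ is a gamma mixture with all scales at least $a/\beta$.

No compatibility between the representations for different sets is required. We take $\beta\ge2$ to be an integer.

**Theorem 9.** Let $(V,\rho)$ be finite with diameter $\Delta$, and let $(Z_x)_{x\in V}$ be nonnegative and satisfy (H1) and (H2). Let $o\in V$ and $u\ge1$. With probability at least $1-e^{-u^2}$, the following implication holds: if $Z_o>3\beta u\Delta$ or $\min_VZ>0$, then

$$\max_VZ\ge Z_o+c\,\gamma_2(V,\rho)-Cu\Delta.$$

Here $c,C>0$ depend only on $\alpha$ and $\beta$.

### 3.1 One scale

We need two estimates on gamma variables. The Chernoff exponent for a deviation of $\xi_k$ to the level $ks$ is $k(s-1-\log s)\ge k(\sqrt s-1)^2$. Therefore

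$$P\big(|\sqrt{\xi_k}-\sqrt k|>u\big)\le2e^{-u^2}\qquad(k,u\ge0).\tag{2}$$

For $k\ge\alpha$, let $f$ be the density of $\sqrt{\xi_k}$. By Stirling's formula, $f(\sqrt k)$ is bounded below by a positive constant depending only on $\alpha$. Using $\log(1+x)\ge x-x^2/2$, we get for $v\ge0$

$$f(\sqrt k+v)=f(\sqrt k)\Big(1+\frac v{\sqrt k}\Big)^{2k-1}e^{-2v\sqrt k-v^2}\ge\frac{f(\sqrt k)\,e^{-2v^2}}{1+v/\sqrt\alpha}.$$

Integrating over $[v,v+1]$ gives

$$P\big(\sqrt{\xi_k}\ge\sqrt k+v\big)\ge c_\alpha e^{-3(v+1)^2}\qquad(k\ge\alpha,\ v\ge0).\tag{3}$$

For a nonempty set $W$, define the empirical median $q(W)$ as the $\lceil|W|/2\rceil$-th largest of the values $Z_w$, $w\in W$.

**Lemma 10.** Suppose $Z$ is a gamma mixture on $W$ with all scales at least $s$, and $N=|W|$ is sufficiently large in terms of $\alpha$. Then

$$P\Big(q(W)>0,\ \max_WZ<q(W)+\tfrac13s\sqrt{\log N}\Big)\le2e^{-\sqrt N/4}.$$

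*Proof.* Condition on $K$. Put $m_w=s_w(\sqrt{K_w}+2)1\{K_w>0\}$, and let $m_*$ be the $\lceil N/4\rceil$-th largest of the $m_w$.

At least $3N/4$ indices have $m_w\le m_*$. By (2), each of them satisfies $Z_w\le m_*$ with probability at least $0.96$, independently of the others. By Hoeffding's inequality, more than $N/2$ of them do so, outside an event of probability $e^{-N/11}$. In that case $q(W)\le m_*$. If $m_*=0$, this proves the bound.

If $m_*>0$, then at least $N/4$ indices have $m_w\ge m_*$, and these have $K_w\ge\alpha$. By (3), for large $N$, each of them satisfies $Z_w\ge m_*+\frac13s\sqrt{\log N}$ with probability at least $N^{-1/2}$. The probability that none does is at most $e^{-\sqrt N/4}$. Adding the two error terms proves the lemma. ∎

### 3.2 Adding the scales

Suppose $W\subset B(x,\delta)$. If $q(W)<Z_x-\beta u\delta$, then more than half of the $w\in W$ satisfy $Z_w<Z_x-\beta u\delta$. Markov's inequality and (H1) give

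$$P\big(q(W)<Z_x-\beta u\delta\big)\le12e^{-u^2}\qquad(u\ge1).\tag{4}$$

This bound does not depend on $|W|$.

*Proof of Theorem 9.* For nonempty $H\subset V$, let $\Phi_n(H)\in[0,\infty]$ be the supremum of those $f\ge0$ for which some nonempty deterministic $W\subset H$ satisfies

$$P\Big(q(W)>0,\ \max_HZ<q(W)+f\Big)\le N_{n+1}^{-2}.\tag{5}$$

Call such a $W$ a *witness* for $f$. Every $W$ is a witness for $f=0$. The probability in (5) is nondecreasing and left-continuous in $f$, and there are finitely many sets $W$. So every finite $f\in[0,\Phi_n(H)]$ has a witness. The quantity $\Phi_n(H)$ increases with $H$ and decreases with $n$.

**Step 1: the growth condition.** Let $r=128\beta^2$. We claim that there is $n_1=n_1(\alpha,\beta)$ such that, for $n\ge n_1$ and every $(a,r)$-separated family of $m=N_{n+1}$ sets,

$$\Phi_n\Big(\bigcup_iH_i\Big)\ge b+\min_i\Phi_{n+1}(H_i),\qquad b=\frac{a2^{n/2}}{16\beta}.\tag{6}$$

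Take a finite $f\in[0,\min_i\Phi_{n+1}(H_i)]$. Choose witnesses $W_i\subset H_i$ for $f$ at level $n+1$, and points $x_i\in H_i$. The $x_i$ are $a/2$-separated and form a set of diameter at most $3ra$.

For large $n$, (H2) gives a set $W\subset\{x_1,\dots,x_m\}$ with $|W|\ge m/(6\beta r)\ge\sqrt m$ on which $Z$ is a gamma mixture with scales at least $a/(2\beta)$. Note that

$$\frac13\cdot\frac a{2\beta}\sqrt{\log|W|}\ge\frac{\sqrt{\log2}}{6\beta}\,a2^{n/2}\ge2b.$$

We discard three kinds of events.

- The event $\{q(W)>0,\ \max_WZ<q(W)+2b\}$. By Lemma 10, for large $n$ it has probability at most $2e^{-m^{1/4}/4}\le\frac12m^{-2}$.
- For each $i$, the event $\{q(W_i)<Z_{x_i}-b\}$. Apply (4) with $\delta=2a/r$ and $u=4\cdot2^{n/2}$. The probability is at most $12e^{-16\cdot2^n}\le m^{-4}$.
- For each $i$, the event $\{q(W_i)>0,\ \max_{H_i}Z<q(W_i)+f\}$. Its probability is at most $N_{n+2}^{-2}=m^{-4}$.

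The total probability discarded is at most $\frac12m^{-2}+2m^{-3}\le m^{-2}$.

Suppose none of these events occurs and $q(W)>0$. Then some $i$ has $Z_{x_i}\ge q(W)+2b$. For this $i$ we have $q(W_i)\ge q(W)+b>0$, and hence

$$\max_{H_i}Z\ge q(W)+b+f.$$

Thus $W$ is a witness for $b+f$ in $\bigcup_iH_i$ at level $n$. This proves (6).

**Step 2: partitioning.** For $k\ge n_1$ we claim that

$$\Phi_k(V)\ge c\,\gamma_2(V,\rho)-C2^{k/2}\Delta.\tag{7}$$

We may assume $\Phi_k(V)<\infty$. Apply (T3) to

$$F_n=16\beta\,\Phi_{\max(n,k)}+\Delta\sum_{n\le j<k}2^{j/2}.$$

For $n\ge k$ the growth condition is (6). For $n<k$ it follows from monotonicity and $a\le\Delta$. This proves (7).

**Step 3: conclusion.** Let $k\ge n_1$ be least with $2^k\ge u^2$, so that $2^{k/2}\le Cu$. Let $W$ be a witness at level $k$ for the positive part of the right side of (7). The event in (5) then has probability at most $N_{k+1}^{-2}\le\frac12e^{-u^2}$.

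By (4), $q(W)\ge Z_o-3\beta u\Delta$ outside an event of probability $12e^{-9u^2}\le\frac12e^{-u^2}$. Off these two events, either hypothesis in the theorem implies $q(W)>0$, and the conclusion follows. ∎

## 4. Foster's inequality without reversibility

The next lemma is the source of (H2).

**Lemma 11.** Let $A$ be an invertible $n\times n$ matrix with non-positive off-diagonal entries and nonnegative row sums. Suppose $\psi=A^{-1}$ has unit diagonal and $1-\psi_{xy}\psi_{yx}\ge a^2$ for all $x\ne y$, where $0<a\le1$. Then $\operatorname{tr}A\le3n/a^2$. In particular, at least half of the indices satisfy $A_{xx}\le6/a^2$.

*Proof.* Write $c_{xy}=-A_{xy}$ for $x\ne y$, and $c_{xx}=0$. We first prove, without the assumptions on $\psi$, that

$$\sum_{x,y}A_{xy}\psi_{xy}\le n.\tag{8}$$

This is the trace inequality of Fiedler, Johnson, Markham and Neumann [9]. We include a proof for completeness.

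By perturbation, assume that the off-diagonal entries are negative and the row sums positive. These properties pass to principal submatrices and make $\psi$ entrywise positive. We use induction on $n$; the case $n=1$ is trivial.

Delete index $n$ from $A$, invert, and pad the result with zeros to obtain $\psi'$. With $p_x=\psi_{xn}$ and $v_y=\psi_{ny}$, block inversion gives

$$\psi_{xy}=\psi'_{xy}+p_xv_y/\psi_{nn}.$$

Also $Ap=e_n$ and $v^TA=e_n^T$, so $v^TAp=\psi_{nn}$. It therefore suffices to show that $p^TAv\le v^TAp$.

Put $f_{xy}=v_xc_{xy}p_y$. The equations for $p$ and $v$, together with $p_n=v_n$, give $\sum_yf_{xy}=\sum_yf_{yx}$ for every $x$. With $h_x=p_x/v_x$,

$$\sum_{x,y}p_xc_{xy}v_y=\sum_{x,y}f_{xy}\frac{h_x}{h_y}\ge\sum_{x,y}f_{xy}(1+\log h_x-\log h_y)=\sum_{x,y}f_{xy}.$$

The diagonal contributions to $p^TAv$ and $v^TAp$ are equal, so (8) follows.

Now return to the hypotheses of the lemma. The matrix $\psi$ is the Green matrix of the transient chain with generator $-A$. Since its diagonal is one, its entries are hitting probabilities and lie in $[0,1]$. From $A\psi=I$,

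$$A_{xx}=1+\sum_yc_{xy}\psi_{yx}.\tag{9}$$

Since $A_{xx}\ge\sum_yc_{xy}$, (9) and (8) give, respectively,

$$\sum_{x,y}c_{xy}(1-\psi_{yx})\le n,\qquad\sum_{x,y}c_{xy}(1-\psi_{xy})\le n.$$

For $x\ne y$ we have $a^2\le(1-\psi_{xy})+(1-\psi_{yx})$. Hence $\sum c_{xy}\le2n/a^2$, and (9) gives $\operatorname{tr}A\le n+2n/a^2$. ∎

## 5. Local times

### 5.1 The process watched on a finite set

Let $\mathbf e$ be an independent exponential time of mean one. Fix any starting point and put

$$Z_x=\sqrt{L^x_{\mathbf e}}.$$

We use two standard facts; see [4, Chapter V] and [16]. First, $L^x$ is a continuous additive functional with fine support $\{x\}$. Second, a right process time-changed by the inverse of a continuous additive functional is a right process on the fine support of that functional.

Given a finite set $W\subset S$, kill $X$ at $\mathbf e$ and time-change it by the inverse of $\sum_{w\in W}L^w$. The result is a continuous-time Markov chain on $W$, possibly started in the cemetery. Its occupation times are the local times $L^w$. Its Green matrix is $(E^xL^y_{\mathbf e})=\psi_W$, so its generator is $-A$, where $A=\psi_W^{-1}$.

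Given the jump chain, the holding times are independent exponentials, with rate $A_{ww}$ at $w$. Hence $Z|_W$ is a gamma mixture with scales $A_{ww}^{-1/2}$, in which $K_w$ is the number of visits to $w$.

**Lemma 12.** The field $Z$ satisfies (H1) and (H2) for the metric $d$, with $\alpha=1$ and $\beta=3$. Moreover, for $M,u>0$,

$$P\Big(\sup_{t\le\mathbf e}|M\wedge L^x_t-M\wedge L^y_t|>2u\sqrt M\,d(x,y)\Big)\le2e^{-u^2}.\tag{10}$$

The bound (10) is the analogue of [5, Theorem 1.1(b)]; see also [7, Lemma 3.1].

*Proof.* Hypothesis (H2) follows from Lemma 11 applied to $\psi_F^{-1}$.

Now let $W=\{x,y\}$ and write $d=d(x,y)$. Inverting the $2\times2$ matrix gives $A_{xx}=A_{yy}=d^{-2}$. The chain alternates between the two points until it dies, so $|K_x-K_y|\le1$. By (2), $|Z_x-Z_y|\le(2u+1)d$ outside an event of probability $4e^{-u^2}$. This gives (H1).

For (10), divide the holding times at $x$ and at $y$ by $d^2$, and extend them to two independent infinite sequences of standard exponentials. Let $Q$ be the compound Poisson process whose waiting times are the first sequence and whose jumps are the second. By alternation, for $t\le\mathbf e$, the inequality $L^x_t\ge d^2s$ implies $L^y_t\ge d^2Q_{s-}$. Therefore

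$$\sup_{t\le\mathbf e}\big(M\wedge L^x_t-M\wedge L^y_t\big)\le d^2\sup_{s\le M/d^2}(s-Q_s).$$

The process $s-Q_s$ is a martingale, and $Ee^{\lambda(s-Q_s)}=e^{s\lambda^2/(1+\lambda)}\le e^{s\lambda^2}$ for $\lambda>0$. Doob's inequality with $\lambda=ud/\sqrt M$ gives the one-sided bound $e^{-u^2}$. Exchanging $x$ and $y$ completes the proof. ∎

### 5.2 Proof of Theorem 2

Let $U_k$ be a decreasing base of open neighbourhoods of $x$. Their $d$-diameters $\Delta_k$ tend to $0$. Choose $u_k\to\infty$ with $u_k\Delta_k\to0$. Put

$$Z^*=\lim_k\sup_{U_k\cap D}Z.$$

Lemma 7(a), applied to $U_k\cap D$ with $u=u_k$, gives $Z^*\le Z_x+48\,\omega_d(x)$ almost surely.

For the lower bound, fix a real number $w<\omega_d(x)$. By (1), there are finite sets $V_k\subset U_k\cap D$ containing $x$ with $\gamma_2(V_k,d)>w$. Under $P^x$ the variable $Z_x^2$ is a standard exponential, so $P^x(Z_x>9u_k\Delta_k)\to1$. By Theorem 9, with probability tending to one,

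$$\sup_{U_k\cap D}Z\ge Z_x+cw-Cu_k\Delta_k.$$

Letting $k\to\infty$ and then $w\uparrow\omega_d(x)$ gives $Z^*\ge Z_x+c\,\omega_d(x)$ almost surely.

This proves the theorem at time $\mathbf e$. By Fubini's theorem, it holds almost surely for Lebesgue-almost every $t$. The function $t\mapsto\inf_U\sup_{y\in U\cap D}\sqrt{L^y_t}$ is nondecreasing, and $t\mapsto L^x_t$ is continuous. Approximating $t$ from below and from above extends the two bounds to every $t>0$. ∎

### 5.3 Proof of Theorem 1

*Necessity.* Suppose $gL$ has a jointly continuous version. Let $y_n\to x$ and work under $P^x$.

Almost surely $L^x_t>0$ for all $t>0$. So for each $t>0$ we have $L^{y_n}_t>0$ for large $n$, and hence $T_{y_n}\to0$. Since $x$ is regular, it is visited at arbitrarily small positive times. Therefore the time $R_n$ of the first visit to $x$ after $T_{y_n}$ also tends to $0$. Thus

$$\psi(x,y_n)\psi(y_n,x)=E^xe^{-R_n}\to1,$$

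so $d$ is continuous.

By (H1), $L^{y_n}_{\mathbf e}\to L^x_{\mathbf e}>0$ in probability. Also $g(y_n)L^{y_n}_{\mathbf e}\to g(x)L^x_{\mathbf e}$ almost surely. Hence $g(y_n)\to g(x)$. So $g$ is continuous, and $L$ itself has a jointly continuous version. Theorem 2, with a dense set containing $x$, gives $\omega_d(x)=0$.

*Sufficiency.* Suppose $\omega_d\equiv0$, and fix a countable dense set $D$. For positive integers $M,n$, consider $Y_x=(M\wedge L^x_t)_{t\le n}\in C[0,n]$. The event $\{\mathbf e>n\}$ is independent of $X$, so (10) gives

$$P\big(\|Y_x-Y_y\|>2u\sqrt M\,d(x,y)\big)\le2e^{n-u^2}.$$

Thus $Y$ satisfies (H1) with $\beta=2\sqrt{M(n+1)}$, and Lemma 7(b) applies to it.

It remains to remove the truncation. Apply Lemma 7(a) to $Z$ and condition on $\{\mathbf e>n\}$. This shows that $\sup_{y\in U\cap D}L^y_n<\infty$ almost surely whenever $\gamma_2(U,d)<\infty$. Countably many such open sets $U$ cover $S$, and on each of them the truncation is inactive for large $M$.

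Hence $\lim_{D\ni y\to x}L^y_t$ defines a jointly continuous version of $L$ under every $P^z$. Multiply it by $g$. ∎

### 5.4 Proof of Corollary 3

Write $\ell^x=g(x)L^x$. By [7, Lemma 2.4],

$$\rho(x,y)^2:=\tfrac12E(\phi_x-\phi_y)^2=E^x\ell^x_{T_y}.$$

Abbreviate $d=d(x,y)$ and $\rho=\rho(x,y)$. The strong Markov property gives $E^x\ell^x_{T_y\wedge\mathbf e}=g(x)d^2$, and also $E^z\ell^x_{T_y}\le\rho^2$ for every $z$. Moreover $P^x(\mathbf e<T_y)=1-\psi(x,y)\le d^2$. Splitting at time $\mathbf e$ yields

$$(1-d^2)\rho^2\le g(x)d^2\le\rho^2.$$

The same holds with $g(y)$ in place of $g(x)$, so $1-d^2\le g(y)/g(x)\le(1-d^2)^{-1}$.

Consequently $d$ and $\rho$ define the same topology, $g$ is continuous for it, and the two metrics are comparable on a small ball around each point. Thus $\omega_d\equiv0$ if and only if $\omega_\rho\equiv0$, and in that case $g$ is continuous on $S$.

Theorem 1 and (G) give the equivalence. The last assertion follows from Lemma 8, taking for $S$ a $\rho$-compact set with the $\rho$-topology. ∎

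### 5.5 Proof of Corollary 4

Scale $\eta$ so that $\int(1-e^{-\sqrt2z})\,\eta(dz)=1$. For $y>0$, the $1$-potential density is [10, Section 3]

$$u(x,y)=v(x,y)+e^{-\sqrt2x}\int v(z,y)\,\eta(dz),\qquad v(x,y)=\frac{e^{-\sqrt2|x-y|}-e^{-\sqrt2(x+y)}}{\sqrt2}.$$

We have $v(z,y)\asymp z\wedge y$ on $(0,1]^2$, and $v(z,y)\le2y$ for all $z$. Hence $u(y,y)\asymp yh(y)$ on $(0,1]$, with constants depending on $\eta$.

For $0\le x<y\le1$ we have $\psi(x,y)=u(x,y)/u(y,y)$ and $\psi(y,x)=e^{-\sqrt2(y-x)}$. Therefore

$$d(x,y)^2=\frac{v(y-x,y-x)}{u(y,y)}\asymp\frac{y-x}{y\,h(y)}.\tag{11}$$

Suppose $h(y)/\log\log(1/y)\to\infty$. Let $B$ be a Brownian motion, and put $\phi_y=B_y/\sqrt{yh(y)}$ and $\phi_0=0$. By the law of the iterated logarithm, $\phi$ is continuous on $[0,1]$. Conditioning on $B_x$ shows that $E(\phi_y-\phi_x)^2\ge(y-x)/(yh(y))$. By (G) and (11), $\omega_d\equiv0$.

Otherwise, $h(y)\le C\log\log(1/y)$ along a sequence $y\downarrow0$. For such $y$, consider the points $2^jy$ lying in $[y,\sqrt y]$. Their number is of order $\log(1/y)$. They are $c\,h(y)^{-1/2}$-separated, by (11) and because $h$ is nonincreasing. By the pigeonhole principle, an $a$-separated set of $N$ points has $\gamma_2\ge ca\sqrt{\log N}$. Hence $\omega_d(0)>0$.

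Theorem 1 completes the proof. ∎

## 6. Permanental processes: proof of Theorem 5

Put $\sigma_x=\sqrt{G(x,x)}$, $Z_x=\sqrt{\theta_x}$ and $\widehat Z_x=Z_x/\sigma_x$. We verify (H1) and (H2) for $Z$ and $\bar d$.

**Normalisation.** For finite $W$, let $h=G_W\mathbf 1$, which is a positive vector, and define

$$\psi_{xy}=\frac{G(x,y)\,h_y}{h_x\,G(y,y)},\qquad A=\psi^{-1}.$$

Then $\psi$ has unit diagonal, and $A$ has non-positive off-diagonal entries and positive row sums. The vector $\widehat Z^2|_W$ is $\alpha$-permanental with kernel $\psi$. The quantity $d(x,y)^2=1-\psi_{xy}\psi_{yx}$ does not depend on $W$, and

$$\bar d^2=(\sigma_x-\sigma_y)^2+2\sigma_x\sigma_y\big(1-\sqrt{1-d^2}\big).$$

In particular,

$$(\sigma_x-\sigma_y)^2+\sigma_x\sigma_yd^2\le\bar d^2\le(\sigma_x-\sigma_y)^2+2\sigma_x\sigma_yd^2.\tag{12}$$

Since $\psi_{xz}\ge\psi_{xy}\psi_{yz}$, the angles $\arccos\sqrt{1-d^2}\in[0,\pi/2]$ satisfy the triangle inequality. Any three points can therefore be represented by vectors in $\mathbb R^3$ with these angles and with lengths $\sigma_x$. So $\bar d$ is a metric.

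**Gamma representation.** This step is due to Marcus and Rosen [15]. Let $P$ be the jump matrix of the chain with generator $-A$. Let $z$ be the diagonal matrix with entries $z_w=A_{ww}/(A_{ww}+\lambda_w)$. Then

$$\det(I+\psi\operatorname{diag}\lambda)^{-\alpha}=\det(I-P)^\alpha\prod_wz_w^\alpha\;\exp\Big(\alpha\sum_{j\ge1}\frac{\operatorname{tr}((zP)^j)}j\Big).$$

The exponential is a power series in the $z_w$ with nonnegative coefficients, and $z_w^k$ is the Laplace transform of $\xi_k/A_{ww}$. So $\widehat Z|_W$ is a gamma mixture with scales $A_{ww}^{-1/2}$ and shapes in $\{\alpha,\alpha+1,\dots\}$. When $W=\{x,y\}$, the series depends only on $z_xz_y$, so the two shapes are equal.

**(H1).** By (2), outside an event of probability $6e^{-u^2}$ we have both $|\widehat Z_x-\widehat Z_y|\le2u\,d(x,y)$ and $\widehat Z_x\le\sqrt\alpha+u$. Label the points so that $\sigma_x\ge\sigma_y$. Then (12) gives

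$$|Z_x-Z_y|\le(\sigma_x-\sigma_y)\widehat Z_x+\sigma_y|\widehat Z_x-\widehat Z_y|\le(\sqrt\alpha+3u)\,\bar d(x,y).$$

**(H2).** Let $F$ be $a$-separated for $\bar d$, with diameter at most $Ma$ and $|F|\ge10M$. Then $\sigma$ varies by at most $Ma$ on $F$. So there is $F'\subset F$ with $|F'|\ge|F|/(5M)\ge2$ on which $\sigma$ varies by at most $a/4$.

Let $s=\max_{F'}\sigma$. By (12), $d(x,y)\ge a/(2s)$ for distinct $x,y\in F'$. Thus $s\ge a/2$, and so $\sigma\ge s/2$ on $F'$. By Lemma 11 applied to $F'$, at least half of its points satisfy $A_{ww}\le24s^2/a^2$. At these points the scales of $Z$ are $\sigma_wA_{ww}^{-1/2}\ge a/10$.

Both hypotheses therefore hold with any integer $\beta\ge10+\sqrt\alpha$. Also $Z_x>0$ almost surely for each $x$.

**Part (a).** Let $\sigma_*=\sup_x\sigma_x$. Each $\theta_x$ has the law of $\sigma_x^2\xi_\alpha$. So $E\sup\theta\ge\alpha\sigma_*^2$, and $\sup\theta=\infty$ almost surely if $\sigma_*=\infty$.

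If $\sigma_*<\infty$, the diameter is at most $2\sigma_*$, and Lemma 7(a) gives the upper bound. By Theorem 9, for each finite $V\subset S$ and $u\ge1$,

$$P\Big(\sup_SZ\ge c\,\gamma_2(V,\bar d)-Cu\sigma_*\Big)\ge1-e^{-u^2}.$$

This gives the lower bound. It also gives almost sure unboundedness when $\gamma_2(S,\bar d)=\infty$.

**Part (b).** Sufficiency is Lemma 7(b).

Conversely, suppose $\theta$ is continuous and $y_n\to x$. The one-dimensional laws show that $\sigma_{y_n}\to\sigma_x$. The fourth moments are then bounded, so $\theta_{y_n}\to\theta_x$ in $L^2$. Since $\operatorname{Cov}(\theta_x,\theta_y)=\alpha G(x,y)G(y,x)$, we get $\bar d(x,y_n)\to0$.

Thus $\bar d$ is continuous. The argument of Section 5.2 gives $Z^*\ge Z_x+c\,\omega_{\bar d}(x)$ almost surely. Continuity gives $Z^*=Z_x$, so $\omega_{\bar d}(x)=0$. ∎

## 7. Blanket times: proof of Theorem 6

Put $H=\max\kappa$ and $\Gamma=\gamma_2(V,\sqrt\kappa)$, so that $\Gamma^2\ge H$. Given $s\ge2H$, apply Section 5.1 to the chain sped up by the factor $s$. In the original time scale, $\mathbf e$ has mean $s$ and $\psi(x,y)=E^xe^{-T_y/s}$.

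Let $R$ be the duration of a round trip from $x$ to $y$ and back. Then $P^x(R>\mathbf e)=d(x,y)^2$ and $E^x(R\wedge\mathbf e)=s\,d(x,y)^2$. Given $R>\mathbf e$, the remaining time has mean at most $2H$. Therefore

$$\frac{\kappa(x,y)}{2s}\le d(x,y)^2\le\frac{\kappa(x,y)}s.\tag{13}$$

The functionals $\ell^x$ and $L^x$ are proportional. We have $E^\pi\ell^x_{\mathbf e}=s$ and $E^\pi L^x_{\mathbf e}=E^\pi e^{-T_x/s}\in[1-H/s,1]$. Hence

$$(1-H/s)\,\ell^x_{\mathbf e}\le sZ_x^2\le\ell^x_{\mathbf e}.\tag{14}$$

**Upper bound.** Put $\varepsilon=1-\delta$ and $s=C_0u^2\Gamma^2/\varepsilon^2$, where $u\ge1$ and $C_0$ is a large universal constant. Then $H/s\le\varepsilon/2$. By Lemma 7(a) and (13), $\max Z-\min Z\le\varepsilon/8$ outside an event of probability $e^{-u^2}$.

If also $\mathbf e\ge s$, then $\max_x\ell^x_{\mathbf e}\ge s$, so $\max Z\ge1/2$. In that case (14) gives

$$\min_x\ell^x_{\mathbf e}\ge(1-\varepsilon/4)^2(1-\varepsilon/2)\max_x\ell^x_{\mathbf e}\ge\delta\max_x\ell^x_{\mathbf e}.$$

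The event $\{s\le\mathbf e\le2s\}$ is independent of the chain and has probability greater than $1/5$. So $P^z(\tau_\delta>2s)\le5e^{-u^2}$. Integrating over $u$ gives the upper bound.

**Lower bound.** Take $s=C_1H$, where $C_1$ is a large universal constant, and start the chain at $o$. The $d$-diameter of $V$ is at most $C_1^{-1/2}$, and $Z_o^2$ is a standard exponential. Theorem 9 with $u=1$ therefore gives $\max Z\ge c\,\gamma_2(V,d)$ with probability at least $1/2$. By (13) and (14),

$$m:=\max_zE^z\max_x\ell^x_{\mathbf e}\ge c'\Gamma^2.$$

Note that $m<\infty$, since $V$ is finite.

Run three consecutive blanket periods, resetting the occupation counts after each, and let $\zeta$ be their total length. Since $\min_x\ell^x_t\le t$ for all $t$, we have $\max_x\ell^x_\zeta\le\zeta/\delta$.

Each period visits every state. Choose $x,y$ with $\kappa(x,y)=H$. By time $\zeta$ the chain has visited $x$, $y$ and $x$ in that order, so

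$$P^z(\zeta<\mathbf e)\le1-d(x,y)^2\le1-\frac1{2C_1}.$$

The strong Markov property at $\zeta$ and the lack of memory of $\mathbf e$ give

$$m\le\frac3\delta\max_zE^z\tau_\delta+\Big(1-\frac1{2C_1}\Big)m.$$

Hence $\max_zE^z\tau_\delta\ge\delta m/(6C_1)\ge c\,\delta\,\Gamma^2$. ∎
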